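# Finite heat conductivity and the crossover exponent of a three dimensional anharmonic crystal with conservative noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the unpinned Fermi-Pasta-Ulam crystal of length $N$ and width $W$, in which neighboring atoms exchange momenta at an arbitrarily small positive rate. For every temperature and anharmonicity we prove that the finite-size Green-Kubo conductivity satisfies $N^{-o(1)}g^{1/2}\le\kappa\le Cg$, where $g=1+\sqrt N/W^2$. The crossover from one to three dimensional conduction therefore occurs at $W_c=N^{1/4+o(1)}$. For the crystal between Langevin baths we prove that the linear response conductivity stays bounded above and away from zero whenever $W\ge\sqrt N$.

Fourier's law requires the thermal conductivity $\kappa$ to stay finite as a sample grows. Deriving this from lattice dynamics is an old problem [1]. Saito and Dhar [2] simulated Fermi-Pasta-Ulam (FPU) slabs of size $N\times W\times W$. They concluded that $\kappa$ is finite in three dimensions, and suggested that three dimensional behavior sets in at a width $W_c\sim N^a$ with an undetermined exponent $0<a<1$. Later lattice simulations support the finiteness, but place the crossover at shorter lengths [3]. For fluids the crossover has been studied by simulation and by hydrodynamic arguments [4].

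Rigorous results exist when a noise conserving energy and momentum is added. Basile, Bernardin and Olla [5] solved the harmonic case. For unpinned anharmonic crystals they bounded the finite-size Green-Kubo conductivity from above, assuming $0<c\le V''\le C$. This excludes the FPU potential, and they left diverging lower bounds open. Bernardin and Gonçalves [6] obtained such a bound, with exponent $1/4$, for a related chain with exponential interactions. Their proof uses the orthogonal polynomials of a product Gibbs measure. Doyon [7] derived superdiffusive bounds under clustering hypotheses.

Here we prove finiteness and determine $a=1/4$ for the Hamiltonian of Ref. [2] with conservative noise. The main step is a lower bound that is uniform in the width, although the Gibbs measure is neither Gaussian nor a product. To our knowledge the divergence it gives is new even for the noisy FPU chain, $W=1$. The noise is essential to the proofs, and the deterministic problem remains open.

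## *Model.—*

There are $\Omega=NW^2$ sites $x=(x_1,x_2,x_3)$, with $1\le W\le N$ and periodic transverse directions. We call $e_1$ the axial direction. For a bond $b=(x,x+e_i)$ put $r_b=(Dq)_b=q_{x+e_i}-q_x$. The Hamiltonian is

$$H=\sum_x\frac{p_x^2}{2}+\sum_bV(r_b),\qquad V(r)=\frac{r^2}{2}+\frac{\nu r^4}{4},\quad \nu>0 .$$

The momenta at the two ends of each bond are exchanged at rate $\lambda>0$. The generator is $L=A+\lambda S$, where $A$ is the Liouville operator and $Sf=\sum_b[f(p^b)-f(p)]$. The conductivity depends on $\nu$ and $T$ only through $\nu T$ [2], so we set $T=1$. Gibbs averages are written $\langle\cdot\rangle$. The total Hamiltonian heat current is

$$J=p\cdot F,\qquad F_x=-\tfrac12\sum_{\text{axial }b\ni x}V'(r_b).$$

*Periodic crystal.* As in Refs. [3,5], we cut off the Green-Kubo integral at a time of the order of the sound traversal time. We use an exponential cutoff:

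$$\kappa_{\rm GK}(N,W)=\frac\lambda2+\frac1\Omega\int_0^\infty e^{-t/N}\langle J(t)J(0)\rangle\,dt .$$

The first term is the direct contribution of the exchanges.

*Driven crystal.* As in Ref. [2], we fix $q=0$ on layers $0$ and $N+1$, and attach Langevin baths of friction $\gamma$ and temperatures $1\pm\Delta T/2$ to layers $1$ and $N$. Bonds to the walls are omitted from $S$ and $J$. At $\Delta T=0$ the baths add $S_B=\gamma\sum_{x_1\in\{1,N\}}(\partial_{p_x}^2-p_x\partial_{p_x})$ to $L$.

Half the difference of the powers supplied by the two baths is $\gamma W^2\Delta T/2-\phi$, where

$$\phi=\frac\gamma2\Big(\sum_{x_1=1}p_x^2-\sum_{x_1=N}p_x^2\Big).$$

The density relative to equilibrium acquires the source $\Delta T\,\phi$. We therefore define the conductivity by the linear response formula for open systems [8],

$$\kappa_{\rm NE}=\frac{N-1}{W^2}\Big[\frac{\gamma W^2}{2}-\langle\phi\,(z-L)^{-1}\phi\rangle\Big],\qquad z\downarrow0 .$$

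Our bounds hold for every limit point as $z\downarrow 0$.

## *Results.—*

We first state the dependence on the width. Put $g=1+\sqrt N/W^2$.

**Theorem 1.** *For all $\nu,\lambda>0$ there is a constant $C$ such that, for all large $N$ and all $1\le W\le N$,*

$$e^{-C\sqrt{\log N}\,\log\log N}\,g^{1/2}\le\kappa_{\rm GK}(N,W)\le Cg .$$

Thus $\kappa_{\rm GK}$ is bounded for $W\ge N^{1/4}$, and diverges at least as $N^{\epsilon-o(1)}$ for $W\le N^{1/4-\epsilon}$. Fix any threshold above $2C$, and let $W_c$ be the smallest width beyond which $\kappa_{\rm GK}$ stays below it. Then $W_c=N^{1/4+o(1)}$.

**Theorem 2.** *There is a numerical constant $C_0$ such that, for $N\ge2$,*

$$\frac{\lambda/2}{1+\lambda/[\gamma(N-1)]}\le\kappa_{\rm NE}\le\frac\lambda2+\frac{C_0(1+3\nu)}{\min(\lambda,\gamma)}\Big(1+\frac N{W^2}\Big).$$

Below, $\lesssim$ hides constants that depend only on $\nu$ and $\lambda$. The symbols $|\cdot|$, $\|\cdot\|_{\rm op}$ and $\|\cdot\|_{\rm HS}$ denote the Euclidean, operator and Hilbert-Schmidt norms.

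## *Finiteness of the conductivity.—*

Let $\mathcal S=L-A$, and put $\|f\|_\pm^2=\langle f(z-\mathcal S)^{\pm1}f\rangle$. We use the standard resolvent bounds [9], valid for smooth $f$ with polynomially bounded derivatives:

$$\frac{\langle jf\rangle^2}{\|f\|_+^2+\|Af\|_-^2}\le\langle j(z-L)^{-1}j\rangle\le\|j\|_-^2 .\tag{1}$$

Indeed, with $u=(z-L)^{-1}j$ the middle term is $\|u\|_+^2\le\|j\|_-\|u\|_+$. Also $|\langle jf\rangle|\le\|u\|_+\|(z-\mathcal S+A)f\|_-$, and the cross term in the last norm vanishes because $A$ is antisymmetric.

The Brascamp-Lieb inequality [10] gives $\langle r_b^2\rangle\le1$. It also controls the stress without any upper bound on $V''$. The function $v\cdot V'(r)$ has mean zero and gradient $D^TV''v$, while the potential energy has Hessian $D^TV''D$. Since $V''D(D^TV''D)^{-1}D^TV''\le V''$,

$$\langle(v\cdot V')^2\rangle\le\sum_bv_b^2\langle V''(r_b)\rangle\le(1+3\nu)|v|^2 .\tag{2}$$

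The covariance matrix of $F$ is therefore at most $1+3\nu$. As in Ref. [5], the noise can be inverted on functions linear in $p$, because $-S(p\cdot v)=p\cdot D^TDv$.

*Upper bound in Theorem 1.* In the periodic crystal we always take $z=1/N$ and $G=(z+D^TD)^{-1}$. The eigenvalues of $D^TD$ are $\omega_k^2=4\sum_i\sin^2(k_i/2)$. Modes with transverse wave vector $k_\perp=0$ contribute $O(N^{3/2})$ to $\operatorname{tr}G$. The others contribute $O(N\sum_{k_\perp\ne0}|k_\perp|^{-1})=O(\Omega)$. Hence

$$\|J\|_-^2\lesssim\operatorname{tr}G\lesssim\Omega g ,\tag{3}$$

and (1) gives the bound.

*Proof of Theorem 2.* Let $\beta_x$ decrease linearly from $1/2$ on layer $1$ to $-1/2$ on layer $N$. Let $h=\sum_x\beta_x\mathcal E_x$, where the site energy $\mathcal E_x$ includes half of each adjacent interior bond and all of an adjacent wall bond. Direct computation gives

$$S_Bh=-\phi,\quad\langle\phi h\rangle=\frac{\gamma W^2}2,\quad-\langle hSh\rangle=\frac{W^2}{2(N-1)},\quad Ah=-\frac J{N-1}.$$

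The left side of (1) is at least $2\langle jf\rangle-\|f\|_+^2-\|Af\|_-^2$. Take $j=\phi$ and $f=h$, use (2), and let $z\downarrow0$. This gives

$$\kappa_{\rm NE}\le\frac\lambda2+\frac{1+3\nu}{\min(\lambda,\gamma)}\,\frac{\operatorname{tr}(-\Delta_0)^{-1}}{(N-1)W^2},$$

where $\Delta_0$ is the lattice Laplacian with Dirichlet conditions at the walls. Separating $k_\perp=0$ as before shows that the trace is $O(N^2+\Omega)$.

For the lower bound, $-\mathcal Su=\phi$ is solved by $u=c\sum_x\beta_x(p_x^2-1)$ with $c=\gamma/[2\gamma+2\lambda/(N-1)]$. Thus $\|\phi\|_-^2\le\langle\phi u\rangle=\gamma cW^2$, and the right side of (1) completes the proof. ∎

## *Dressed sound modes.—*

We turn to the lower bound in Theorem 1. In a harmonic crystal a good trial function in (1) is the current carried by long axial waves. We will correct this function for the anharmonic response of all the other modes. The strain $r$ ranges over $\mathcal G=\operatorname{Ran}D$. Write $\Pi$ for the orthogonal projection onto $\mathcal G$ and $\nabla$ for the Euclidean gradient on $\mathcal G$.

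*Truncation.* The trial function is built from a modified potential. The dynamics is not modified. Define $r_*$ by $\nu r_*^4/4=100\log N$. Fix a smooth even function $h_0$ with $0\le h_0(s)\le s^2$, equal to $s^2$ for $|s|\le1$ and constant for $|s|\ge2$. Set

$$\tilde V''(r)=1+3\nu r_*^2h_0(r/r_*),\qquad\tilde V(0)=\tilde V'(0)=0.$$

Then $\tilde V\le V$, with equality on $[-r_*,r_*]$, and

$$1\le\tilde V''\le\Lambda,\qquad|\tilde V'''|,|\tilde V''''|\le\Lambda,\qquad\Lambda=C\sqrt{\log N}.$$

Let $\mathbb E$ and $\|\cdot\|_\ell$ denote the expectation and the $L^\ell$ norm in the Gibbs measure of $\tilde V$.

Remove the anharmonic part of a single bond $b$. In the resulting measure the fourth moment of $r_b$ is at most $3$ [10]. Jensen's inequality then gives $\langle e^{V(r_b)-r_b^2/2}\rangle\le e^{3\nu/4}$, and likewise for $\tilde V$. So in both Gibbs measures

$$\operatorname{Prob}\big(\max_b|r_b|>r_*\big)\lesssim N^{-97}.\tag{4}$$

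Together with $\tilde V\le V$, this implies $\langle u\rangle\le2\,\mathbb Eu$ for all $u\ge0$ when $N$ is large.

Since $\tilde V''\ge1$, we have the Poincaré and moment inequalities [10,11]

$$\operatorname{Var}u\le\mathbb E|\nabla u|^2,\qquad\|u-\mathbb Eu\|_\ell\le\sqrt\ell\,\|\nabla u\|_\ell\quad(\ell\ge2).\tag{5}$$

Put $\Gamma=\operatorname{diag}\tilde V''(r_b)$. The adjoint of $\nabla$ is $\delta Z=\tilde V'\cdot Z-\operatorname{div}Z$. Two integrations by parts give, for $\mathcal G$-valued fields $Z$,

$$\mathbb E(\delta Z)^2=\mathbb E\big[\operatorname{tr}(\nabla Z\,\nabla Z)+Z\cdot\Gamma Z\big]\le\mathbb E\|\nabla Z\|_{\rm HS}^2+\Lambda\,\mathbb E|Z|^2.\tag{6}$$

*Response fields.* Let $r_t$ be the auxiliary diffusion with generator $\mathcal L=-\delta\nabla$. Its Jacobian $U_t=\partial r_t/\partial r_0$ solves $\dot U=-\Pi\Gamma U$, so $\|U_t\|_{\rm op}\le e^{-t}$. For $\theta\in\mathcal G$ define

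$$\zeta[\theta]=\nabla(-\mathcal L)^{-1}(\theta\cdot r)=\int_0^\infty\mathbb E[U_t^T\theta\mid r_0=r]\,dt .$$

This is the Helffer-Sjöstrand, or Stein kernel, construction [12]. The field $\zeta$ is linear in $\theta$ and even in $r$. It is smooth with bounded derivatives, because the drift is contractive and has bounded derivatives. It satisfies

$$\delta\zeta=\theta\cdot r,\qquad-\mathcal L\zeta+\Pi\Gamma\zeta=\theta,\qquad|\zeta|\le|\theta| .\tag{7}$$

Differentiate the middle equation. The symmetric tensors $\nabla\zeta$ and $\nabla^2\zeta$ solve the same equation with $\Pi\Gamma$ acting on each index in turn. With $e_b$ the coordinate vectors, the sources are the restrictions to $\mathcal G$ of

$$-\sum_b\tilde V'''(r_b)\,\zeta_b\,e_b^{\otimes2}$$

and

$$-\sum_b\Big[\tilde V''''(r_b)\,\zeta_b\,e_b^{\otimes3}+\tilde V'''(r_b)\big(e_b\otimes e_b\otimes\nabla\zeta_b+\text{two permutations}\big)\Big].$$

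Each tensor is thus the time integral of its expected source at $r_t$, with $U_t$ applied to every index.

For a three-tensor put $|\mathcal T|_*=\sup_{|v|=1}\|\mathcal T(v,\cdot,\cdot)\|_{\rm HS}$. In this norm the second source is at most $\Lambda|\zeta|_\infty+3\Lambda\|\nabla\zeta\|_{\rm op}$. From now on fix $\ell=\lceil\log N\rceil$, and let $m=\|\max_b|\zeta_b|\,\|_\ell$. Stationarity of $r_t$ gives

$$\|\nabla\zeta\|_{\rm HS}\le\Lambda|\theta|,\qquad\big\|\,\|\nabla\zeta\|_{\rm op}\big\|_\ell\le\Lambda m,\qquad\big\|\,|\nabla^2\zeta|_*\big\|_\ell\le\Lambda^2m .\tag{8}$$

The first of these bounds holds pointwise in $r$.

*Axial waves.* Let $n\le\sqrt N$ and $k_0=2\pi n/N$. The index $\alpha$ runs over $2n$ modes, a cosine and a sine for each $k=2\pi/N,\dots,k_0$. Let $\chi_\alpha$ be the site field $\sqrt{2/\Omega}\cos kx_1$ or $\sqrt{2/\Omega}\sin kx_1$. Let $\theta_\alpha$ be the same function evaluated at the midpoints of the axial bonds, and zero on the other bonds. Both families are orthonormal, and

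$$D\chi_\alpha=\sum_{\alpha'}B_{\alpha\alpha'}\theta_{\alpha'},\qquad D^T\theta_\alpha=\sum_{\alpha'}B_{\alpha'\alpha}\chi_{\alpha'} .$$

The matrix $B$ is antisymmetric. It couples only the two modes with the same $k$, with entries $\pm2\sin(k/2)$.

Write $\rho_\alpha=\theta_\alpha\cdot r$ and $\zeta_\alpha=\zeta[\theta_\alpha]$. By (7), $\mathbb E\zeta_\alpha=\mathbb E[r\rho_\alpha]$. Each nonzero wave vector occurs once in $\mathcal G$, so translation invariance yields

$$\mathbb E\zeta_\alpha=s_\alpha\theta_\alpha,\qquad(1+3\nu)^{-1}\le s_\alpha=\mathbb E\rho_\alpha^2\le1,\tag{9}$$

with $s_\alpha$ depending only on $k$. The lower bound follows from $\mathbb E[\rho_\alpha\,\theta_\alpha\cdot\tilde V']=1$ and from (2), which also holds for $\tilde V$.

The next lemma says that the response to a plane wave is almost as evenly spread as the wave itself. This is what makes the crossover exponent sharp.

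**Lemma 1.** *For $\theta=\theta_\alpha$ we have $m\le M\Omega^{-1/2}$, where $M=e^{C\Lambda\log\Lambda}$.*

The proof bounds the field by its local averages, and bounds the fluctuations of those averages by the field. This strategy comes from stochastic homogenization [13].

*Proof. Step 1: a weighted estimate.* Let $\mathcal D$ be an injective linear map and $P$ the orthogonal projection onto its range. Let $w>0$ be a weight that acts by multiplication on the domain and on the target. Put $\mathcal D_\pm=w^{\pm1}\mathcal Dw^{\mp1}$, and suppose that

$$|(\mathcal D_\pm-\mathcal D)u|\lesssim\varepsilon|\mathcal Du|\quad\text{for all }u.\tag{10}$$

Then $\mathcal D_\pm(\mathcal D^T\mathcal D)^{-1/2}$ are within $O(\varepsilon)$ of the same isometry. Since $wPw^{-1}=\mathcal D_+(\mathcal D_-^T\mathcal D_+)^{-1}\mathcal D_-^T$, we get $\|w^{\pm1}Pw^{\mp1}-P\|_{\rm op}\lesssim\varepsilon$ for small $\varepsilon$.

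Take $\varepsilon=c/\Lambda$ with $c$ small. For $y\in\operatorname{Ran}P$ we have $wPw^{-1}(wy)=wy$. So for diagonal $1\le\Gamma\le\Lambda$,

$$wy\cdot wP\Gamma y=(w^{-1}Pw)(wy)\cdot\Gamma wy\ge\tfrac12|wy|^2 .$$

Suppose now that $y(r)\in\operatorname{Ran}P$ solves $-\mathcal Ly+P\Gamma y=\Xi$. Multiply by $|wy|^{\ell-2}w^2y$ and average. The term containing $-\mathcal L$ is nonnegative, so Hölder's inequality gives

$$\|wy\|_\ell\le2\|w\Xi\|_\ell .\tag{11}$$

Below, a bond carries the weight of its base site. Taking a maximum over all bonds inside an $L^\ell$ norm costs only a factor $(3\Omega)^{1/\ell}\lesssim1$. A length $R$ will be fixed in Step 2.

*Step 2: wide samples, $W\ge R$.* Take $\mathcal Du=(Du,u/R)$ and

$$w_x=(1+d_x)^{-\varepsilon}e^{-\varepsilon d_x/R},$$

where $d_x$ is the distance to an arbitrary site $x_0$. Hardy's inequality on $\mathbb Z^3$, applied after cutting off at distance of order $R$, gives

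$$\sum_x\frac{u_x^2}{(1+d_x)^2}\lesssim|Du|^2+R^{-2}|u|^2 .$$

Across a bond, $\log w$ changes by $O(\varepsilon/(1+d_x)+\varepsilon/R)$. Hence (10) holds. Moreover $(\sum_xw_x^2)^{1/2}\lesssim\Lambda^{3/2}R^{3/2-\varepsilon}$.

Let $\bar\zeta=(1+R^2D^TD)^{-1}\zeta$. Here and below, functions of $D^TD$ act on bond fields componentwise. The vector $y=P(\zeta,0)$ has bond component $\zeta-\bar\zeta$. Extend $\Gamma$ by $1$ on the site component. Since $P(\Pi v,0)=P(v,0)$, equation (7) gives

$$-\mathcal Ly+P\Gamma y=P\big(\theta-(\Gamma-1)\bar\zeta,\,0\big).$$

Apply (11) for every $x_0$. With $\bar m=\|\max_b|\bar\zeta_b|\,\|_\ell$ we obtain

$$m\lesssim\Lambda^{3/2}R^{3/2-\varepsilon}\big(\Omega^{-1/2}+\Lambda\bar m\big).$$

On the other hand $\bar\zeta_b=v\cdot\zeta$ for a fixed vector $v$ with

$$|v|^2=\Omega^{-1}\sum_k(1+R^2\omega_k^2)^{-2}\lesssim R^{-3}.$$

By (5), (8), (9) and $\sqrt\ell\lesssim\Lambda$, it follows that $\bar m\lesssim\Omega^{-1/2}+\Lambda^2R^{-3/2}m$. Combining the two estimates,

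$$m\le C_1\Lambda^{5/2}R^{3/2}\Omega^{-1/2}+C_1\Lambda^{9/2}R^{-\varepsilon}m .$$

Fix $R$ by $R^\varepsilon=2C_1\Lambda^{9/2}$, so that $\log R\lesssim\Lambda\log\Lambda$. Since $m\le1$ is finite, the last term can be absorbed on the left.

*Step 3: narrow samples, $W<R$.* Take $\mathcal D(v,u)=v+Du$. Here $v$ is an axial bond field that is constant on each layer, and $u$ is a site field with zero sum on each layer. The two terms are orthogonal, and $|u|\lesssim W|Du|$. Thus (10) holds for $w_x=e^{-\varepsilon d_x/W}$, where $d_x$ is now the axial distance to $x_0$.

The range of $\mathcal D$ is $\mathcal G\oplus\mathbb R\hat e$, where $\hat e$ is the constant axial field of unit norm. Hence

$$-\mathcal L\zeta+P\Gamma\zeta=\theta+(\hat e\cdot\Gamma\zeta)\,\hat e .$$

Every component of the right side is $O(\Lambda\Omega^{-1/2})$, and $\sum_xw_x^2\lesssim\Lambda W^3$. So (11) gives $m\lesssim(\Lambda R)^{3/2}\Omega^{-1/2}$. ∎

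## *Crossover to one dimensional behavior.—*

Define

$$\xi_\alpha=\sum_{\alpha'}B_{\alpha\alpha'}(\zeta_{\alpha'}-s_{\alpha'}\theta_{\alpha'}),\qquad X=\sum_\alpha\rho_\alpha\xi_\alpha .$$

Our trial function is

$$f=p\cdot\psi,\qquad\psi=\sum_\alpha s_\alpha\rho_\alpha\chi_\alpha+GD^TX .$$

The first term of $\psi$ is the harmonic trial function, and the second is the anharmonic correction. Put

$$\tau=k_0\Lambda^2M\Omega^{-1/2},\qquad\sigma^2=n\Lambda^2\tau^2 .$$

By (8) and Lemma 1, both $\|\nabla\xi_\alpha\|_{\rm op}$ and $|\nabla^2\xi_\alpha|_*$ have $L^2$ norm at most $\tau$. We also have $\mathbb E\xi_\alpha=0$ by (9), and $\mathbb E\nabla\xi_\alpha=0$ by parity.

**Lemma 2.** *The matrix $Y=\nabla X$, with entries $\partial_{b'}X_b$, splits as $Y'+Y''$ so that, for all fixed vectors $v$ and matrices $\Theta$,*

$$\mathbb E|v^TY'|^2\lesssim\sigma^2|v|^2,\qquad\mathbb E(\operatorname{tr}Y'\Theta)^2\lesssim\sigma^2\|\Theta\|_{\rm HS}^2,\qquad\mathbb E\|Y''\|_{\rm HS}^2\lesssim n\sigma^2 .$$

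*Proof.* For scalar functions $u_\alpha$ put $Z=\sum_\alpha u_\alpha\zeta_\alpha$. Then

$$\sum_\alpha\rho_\alpha u_\alpha=\delta Z+\sum_\alpha\zeta_\alpha\cdot\nabla u_\alpha,\qquad\mathbb E(\delta Z)^2\lesssim\Lambda^2\sum_\alpha\mathbb E\big(u_\alpha^2+|\nabla u_\alpha|^2\big).\tag{12}$$

The identity follows from (7). For the bound, use (6) together with the pointwise estimates in (7) and (8). These give $|Z|^2\le\sum u_\alpha^2$ and $\|\nabla Z\|_{\rm HS}\le(\sum|\nabla u_\alpha|^2)^{1/2}+\Lambda(\sum u_\alpha^2)^{1/2}$.

Now $Y=\sum_\alpha\xi_\alpha\theta_\alpha^T+\sum_\alpha\rho_\alpha\nabla\xi_\alpha$. Apply the identity in (12) to each entry of the second sum, and set $Y''=\sum_\alpha(\zeta_\alpha\cdot\nabla)\nabla\xi_\alpha$. Since $|\zeta_\alpha|\le1$, we have $\mathbb E\|Y''\|_{\rm HS}^2\le(2n\tau)^2\lesssim n\sigma^2$.

The remainder $Y'$ consists of the $\delta$ terms and the first sum. The $\delta$ terms obey the first claimed bound by (12), taking for $u_\alpha$ each component of $v^T\nabla\xi_\alpha$ and summing over components. They obey the second by taking $u_\alpha=\operatorname{tr}(\nabla\xi_\alpha\,\Theta)$. This function has mean zero, so $\mathbb Eu_\alpha^2\le\mathbb E|\nabla u_\alpha|^2\le\tau^2\|\Theta\|_{\rm HS}^2$.

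For the first sum, (5) gives $\|v\cdot\xi_\alpha\|_2\le\tau|v|$. Therefore $\sum_\alpha\mathbb E(v\cdot\xi_\alpha)^2\le2n\tau^2|v|^2$, and

$$\Big\|\sum_\alpha\Theta^T\theta_\alpha\cdot\xi_\alpha\Big\|_2\le\tau\sum_\alpha|\Theta^T\theta_\alpha|\le\tau\sqrt{2n}\,\|\Theta\|_{\rm HS}.\qquad∎$$

The field $X$ is odd in $r$, so it has mean zero. For any fixed matrix $O$, Lemma 2 and (5) give

$$\mathbb E|OX|^2\le\mathbb E\|OY\|_{\rm HS}^2\lesssim\sigma^2\big(\|O\|_{\rm HS}^2+n\|O\|_{\rm op}^2\big).\tag{13}$$

We now estimate the three quantities on the left of (1). We will use $n/z\le N^{3/2}\le\Omega g$ repeatedly.

*The norm of $f$.* Taking $O=G^{1/2}D^T$ in (13) gives $\|p\cdot GD^TX\|_+^2\lesssim\sigma^2\Omega$. Since $k_0^2\lesssim z$,

$$\|f\|_+^2\lesssim zn+\sigma^2\Omega .\tag{14}$$

*The overlap with $J$.* We have $F\cdot\chi_\alpha=-\cos(k/2)\,\theta_\alpha\cdot V'$, and integration by parts gives $\langle\rho_\alpha\,\theta_\alpha\cdot V'\rangle=1$. The correction contributes at most $\|J\|_-\|p\cdot GD^TX\|_+$. So by (3) and (9),

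$$|\langle Jf\rangle|\ge cn-C\sigma\Omega\sqrt g .\tag{15}$$

*The norm of $Af$.* For a matrix $K$ write $Q_K=p\cdot Kp-\operatorname{tr}K$. The $q$-derivative of the first term of $\psi$ is $\sum s_\alpha B_{\alpha'\alpha}\chi_\alpha\chi_{\alpha'}^T$. It is antisymmetric and does not contribute to $Q$. Hence

$$Af=Q_K-\delta(D\psi)-(V'-\tilde V')\cdot D\psi,\qquad K=GD^TYD .$$

For the last two terms we use $\|u\|_-^2\le\langle u^2\rangle/z$. Since $|D\psi|\lesssim\sum_\alpha|\rho_\alpha|$, (4) and Hölder's inequality show that the last term contributes $O(N^{-10})$.

For the middle term, note that

$$D\psi=\sum_{\alpha,\alpha'}B_{\alpha\alpha'}\rho_\alpha\zeta_{\alpha'}-zGX .$$

By (7) and the antisymmetry of $B$, the terms quadratic in $\rho$ cancel exactly:

$$\delta\Big(\sum_{\alpha,\alpha'} B_{\alpha\alpha'}\rho_\alpha\zeta_{\alpha'}\Big)=-\sum_\alpha\theta_\alpha\cdot\xi_\alpha .$$

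The mean square of this is at most $(2n\tau)^2\lesssim n\sigma^2$. By (6) and (13), $\mathbb E[\delta(zGX)]^2\lesssim\Lambda\sigma^2(z\operatorname{tr}G+n)$. Therefore

$$\|\delta(D\psi)\|_-^2\lesssim\Lambda\sigma^2\Omega g .\tag{16}$$

It remains to bound $Q_K$. Fix $r$. The noise preserves the space of forms $Q_\Phi$ with $\Phi$ symmetric, so the norm of $Q_K$ can be computed by duality within this space. Gaussian averaging over $p$ gives $\langle Q_KQ_\Phi\rangle=2\operatorname{tr}K\Phi$ and

$$\|Q_\Phi\|_+^2=2z\|\Phi\|_{\rm HS}^2+\lambda\sum_{b=(x,y)}\Big[2(\Phi_{xx}-\Phi_{yy})^2+4\sum_{u\ne x,y}(\Phi_{xu}-\Phi_{yu})^2\Big].$$

Write $\Phi=\Phi'+\operatorname{diag}\eta$, with $\eta_x=\Phi_{xx}-\Phi_{x,x+e_1}$. Consider a bond $(x,y)$ with $x\ne y$. Each of the pairs $\{x,y\}$, $\{x,x+e_1\}$ and $\{y,y+e_1\}$ is one exchange away from $\{x,y+e_1\}$. The last sum therefore controls the differences between the corresponding entries of $\Phi$, and

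$$\|D\Phi'\|_{\rm HS}^2+\eta\cdot G^{-1}\eta\lesssim\|Q_\Phi\|_+^2 .$$

Put $\Theta_\eta=D\operatorname{diag}(\eta)GD^T$. Duality and averaging over $r$ give

$$\|Q_K\|_-^2\lesssim\mathbb E\|GD^TY\|_{\rm HS}^2+\mathbb E\sup_\eta\frac{(\operatorname{tr}Y\Theta_\eta)^2}{\eta\cdot G^{-1}\eta}.$$

By (13), the first term is $\lesssim\sigma^2(\operatorname{tr}G+n/z)\lesssim\sigma^2\Omega g$.

Row $b=(x,y)$ of $\Theta_\eta$ equals $\eta_y(DGD^T)_{b\,\cdot}+(D\eta)_b(GD^T)_{x\,\cdot}$. The rows of $DGD^T$ have norm at most $1$. Those of $GD^T$ have squared norm at most $G_{xx}\lesssim g$. Thus

$$\|\Theta_\eta\|_{\rm HS}^2\lesssim|\eta|^2+g|D\eta|^2\lesssim z^{-1}\,\eta\cdot G^{-1}\eta .$$

So $Y''$ contributes $O(n\sigma^2/z)$ to the second term. For $Y'$, expand $\eta$ in real orthonormal eigenvectors $\eta_k$ of $D^TD$. By Lemma 2 the contribution is

$$\sum_k\frac{\mathbb E(\operatorname{tr}Y'\Theta_{\eta_k})^2}{z+\omega_k^2}\lesssim\sigma^2\sum_k\frac{1+g\omega_k^2}{z+\omega_k^2}\lesssim\sigma^2\Omega g .$$

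Together with (14) and (16), this proves, for $n\ge1$,

$$\|f\|_+^2+\|Af\|_-^2\lesssim zn+\Lambda\sigma^2\Omega g=n\big(z+k_0^2\Lambda^7M^2g\big).\tag{17}$$

*The number of modes.* Choose

$$n=\Big\lfloor\frac{\sqrt N}{\Lambda^4M\sqrt g}\Big\rfloor .$$

Then (17) is $O(zn)$, and (15) gives $|\langle Jf\rangle|\ge cn-CW\sqrt n$. If $n$ exceeds a large constant times $W^2$, (1) yields

$$\kappa_{\rm GK}\gtrsim\frac{n^2}{\Omega zn}=\frac n{W^2}.$$

Otherwise $\kappa_{\rm GK}\ge\lambda/2\gtrsim(n+1)/W^2$. In both cases

$$\kappa_{\rm GK}\gtrsim1+\frac{n+1}{W^2}\ge1+\frac{g-1}{\Lambda^4M\sqrt g}\ge\frac{\sqrt g}{\Lambda^4M}.$$

Since $\log(\Lambda^4M)\lesssim\sqrt{\log N}\log\log N$, Theorem 1 follows. ∎

## *Summary and Discussion.—*

With any positive exchange rate, the unpinned FPU crystal has a bounded, nonvanishing conductivity in three dimensions. This holds both for the Green-Kubo definition and for linear response between heat baths. For the Green-Kubo conductivity, the crossover exponent left undetermined in Ref. [2] is $a=1/4$ at every temperature and anharmonicity. For a fixed width, $\kappa_{\rm GK}\ge N^{1/4-o(1)}$. This gives, for the FPU potential with exchange noise, a diverging lower bound of the kind left open in Ref. [5].

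The value $1/4$ has a simple interpretation. If sound is damped at rate $k^2$, about $\sqrt N$ axial modes cross the sample ballistically, and each adds of order $W^{-2}$ to $\kappa$. In the harmonic crystal this count follows from the solution in Ref. [5]. Theorem 1 shows that phonon interactions of any strength do not shift the resulting exponent. A wire of width $W$ thus conducts normally up to a length $W^{4+o(1)}$. The largest sample of Ref. [2], with $N=16384$ and $W=16$, has $\sqrt N/W^2=1/2$. Our constants depend on $\lambda$, so this comparison is only indicative.

Several questions remain. The upper bounds diverge as $\lambda\to0$, so they do not show that anharmonicity alone suffices for normal conduction. We have not proved that the two conductivities converge as $N\to\infty$, or that they agree. For the driven crystal we treat only linear response, and obtain only $W_c\lesssim N^{1/2}$. Finally, for $W\ll N^{1/4}$ the growth of $\kappa_{\rm GK}$ is located only between $N^{-o(1)}g^{1/2}$ and $g$.
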